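\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{lm}[thry]{Lemma}
\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}\def\F{{\mathbb F}}\def\G{{\mathbb G}}
\def\O{{\mathcal O}}\def\K{{\mathcal K}}\def\J{{\mathcal J}}\def\L{{\mathcal L}}
\def\Xg{{\mathfrak X}}\def\Ug{{\mathfrak U}}\def\Gg{{\mathfrak G}}
\def\kod{\mathrm{kod}}

\begin{document}
\title{Spherical shells and curves on $p$-adic class VII surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the global spherical shell conjecture for smooth proper rigid analytic surfaces over $p$-adic fields: every minimal class VII surface with $b_2>0$ is a Kato surface, so it contains $b_2$ rational curves and a cycle. There is no restriction on $p$, on $b_2$ or on the reduction. The proof constructs a pseudoconvex hypersurface from the dual complex of a formal model, and then fills in one end of the infinite cyclic cover. For odd $p$ we also associate with every elliptic curve over $\F_p$ a class VII surface with $b_2=0$ and no curve.
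\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

The part of the Enriques--Kodaira table which resisted longest is class VII, formed by the surfaces with $b_1=1$ and $\kod=-\infty$. Over $\C$, those with $b_2=0$ are Hopf or Inoue surfaces. For the others, the expected answer goes back to Kato \cite{Ka1} and Nakamura \cite{Na}:

\medskip\noindent
{\bf The GSS conjecture:} {\it A minimal class VII surface with positive second Betti number is a Kato surface, so it has a global spherical shell.}
\medskip

Dloussky, Oeljeklaus and Toma \cite{DOT} reduced this to the existence of $b_2$ rational curves. Using moduli spaces of instantons, Teleman proved the conjecture for $b_2=1$ \cite{Te1} and produced a cycle of curves for $b_2=2$ \cite{Te2}. A proof for all complex surfaces was given in 2026 in the preprint \cite{OA}; see also \cite{Li}.

The classification problem makes equal sense in rigid analytic geometry. There Ueno \cite{Ue} and Mitsui \cite{Mi} treated the surfaces of algebraic dimension 1 and 2. In algebraic dimension 0 one has examples, such as Hopf surfaces \cite{Vo}, but we know of no theorem producing a curve, even for $b_2=1$. The complex results cannot be transported, because the surfaces are not algebraic. Their proofs start from line bundles supplied by Donaldson's diagonalization theorem and the Lefschetz $(1,1)$ theorem, and neither is available. The purpose of this article is to prove the $p$-adic conjecture by a different method.

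A {\it $p$-adic surface} is a smooth, proper, geometrically connected rigid surface $X$ over a complete discretely valued subfield of $\C_p$, for instance a finite extension of $\Q_p$. Curves and minimality refer to $X_{\C_p}$. We denote by $\K$ the canonical bundle and by $b_i$ the de Rham Betti numbers. By \cite{Sc} they agree with the $p$-adic \'etale ones and are the sums of the Hodge numbers. Class VII is defined as above.

Kato's construction takes the following form. Let $B=\{\|z\|\le1\}$ and $B^\circ=\{\|z\|<1\}$ be the closed and open bidiscs over $\C_p$. Let $\pi:\hat B\to B$ be a composition of $b\ge1$ blow-ups above $0$, and let $\sigma$ be an isomorphism of $B$ onto an affinoid domain of $\hat B$, with $\pi\sigma(0)=0$ and $\pi\sigma(B)\subset B^\circ$. In $\hat B\setminus\sigma(B^\circ)$ one identifies $\pi^{-1}(B\setminus B^\circ)$ with $\sigma(B\setminus B^\circ)$ by $\sigma\pi$. A minimal surface obtained in this way is a {\it Kato surface}. For $r$ close to 1 the set $\{r<\|z\|<1\}$ embeds in it with connected complement. This is a {\it global spherical shell}.

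\begin{thry}\label{main}
Every minimal $p$-adic surface of class VII with $b_2>0$ is, over $\C_p$, a Kato surface obtained with $b_2$ blow-ups. It has a global spherical shell and $b_2$ rational curves, some of which form a cycle.
\end{thry}

We will deduce this from a purely numerical statement.

\begin{thry}\label{num}
The same conclusions hold, with $-\K^2$ in place of $b_2$, for every $p$-adic surface satisfying
\begin{equation}\tag{H}
X\text{ is minimal},\qquad \chi(\O_X)\ge0,\qquad \K^2<0 .
\end{equation}
\end{thry}

We do not classify the surfaces with $b_2=0$. We show, however, that this case contains counterparts of the Inoue surfaces, of arithmetic origin.

\begin{thry}\label{inoue}
Let $p$ be odd, and let $A_0$ be an elliptic curve over $\F_p$ with Frobenius eigenvalues $\alpha,\beta$. There is a class VII surface over $\Q_p$ with $b_2=0$ which contains no curve. Over $\C_p$ its tangent bundle is the sum of two flat line bundles with multipliers $\alpha$ and $\beta$.
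\end{thry}

The proof of Theorem \ref{num} uses the fact that the components of the special fibre of a regular formal model are projective, although $X$ is not. The Hodge index theorem on these components shows that the dual complex $\Sigma$ has $b_1(\Sigma)=1$, so $X$ has an infinite cyclic cover $\tilde X$. Real hypersurfaces are replaced by non-separating graphs in $\Sigma$, which we call cuts. There are three steps.

\medskip\noindent
{\bf Claim 1:} {\it There is a rational cut which is strictly convex or flat.}

\smallskip\noindent
{\bf Claim 2:} {\it Under {\rm(H)} there is no flat rational cut.}

\smallskip\noindent
{\bf Claim 3:} {\it The end of $\tilde X$ enclosed by a strictly convex rational cut can be filled in by a point of a normal surface.}
\medskip

The deck transformation then becomes a contraction of this normal surface, and Kato's data can be read off from its minimal resolution.

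Several of the ideas have earlier models. The index computation is close to Cartwright's Hodge index theorem for tropical surfaces \cite{Ca}. Claim 1 combines the Hahn--Banach construction of exact positive currents \cite{HL}, \cite{La} with a compactness argument in the manner of \cite{BFJ}. Claim 2 corresponds to Brunella's characterization of Inoue surfaces \cite{Br}, but its proof uses the $p$-adic logarithm. For Claim 3 we use an algebraic form of the Fourier--Laplace method of Taubes \cite{Ta}, which also underlies \cite{OA}. The last step is the analogue of Kato's theorem on global strongly pseudoconvex hypersurfaces \cite{Ka2}; see also \cite{FFR}.

The first section contains general results. The three claims are proved in sections \ref{cuts}, \ref{flat} and \ref{fill}, and section \ref{end} completes the proof. Theorem \ref{inoue} is proved in section \ref{ex}.

\section{General results}

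\subsection{Rigid surfaces}
We enlarge the ground field $K$ so that its residue field is $k=\bar\F_p$ and $X(K)\neq\emptyset$. Let $R$ be its ring of integers and $\varpi$ a uniformizer. Topological notions refer to Berkovich spaces. We put $q=h^1(\O_X)$ and $p_g=h^2(\O_X)$. We use the following facts (see \cite{Ue}, \cite{Mi}).
\begin{enumerate}
\item[(R1)] Serre duality, the Riemann--Roch formula for line bundles and the genus formula hold. A surface is minimal if and only if it has no $(-1)$-curve.
\item[(R2)] A surface of algebraic dimension 2, in particular one with a line bundle of positive square, is projective. A minimal surface of algebraic dimension 1 is elliptic and has $\K^2=0$.
\item[(R3)] A proper bimeromorphic morphism of smooth quasi-compact surfaces is a composition of point blow-ups. A normal affinoid surface has a minimal resolution, through which every resolution factors.
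\end{enumerate}

\begin{lm}\label{basic}
Assume {\rm(H)}. Then $X_{\C_p}$ has no non-constant meromorphic function, $\K\cdot C\ge0$ for every curve $C$, and $H^0(\K\otimes\L)=0$ whenever $\K\cdot\L=0$. In particular $p_g=0$ and $q\le1$.
\end{lm}
\begin{proof}
A minimal projective surface with $\K^2<0$ is ruled over a curve of genus $\ge2$, so it has $\chi(\O)<0$. By (R2), the algebraic dimension is therefore 0 and the intersection form is negative semidefinite. An irreducible curve with $\K\cdot C<0$ is not in the kernel of this form, so $C^2<0$ and $C$ is a $(-1)$-curve. This is excluded. A non-zero section of $\K\otimes\L$ would now give $\K^2\ge0$.
\end{proof}

\subsection{Models and dual complexes}

\begin{lm}
Every $p$-adic surface has a regular proper formal model $\Xg$ whose special fibre $\sum m_vS_v$ has simple normal crossing support.
\end{lm}
\begin{proof}
An integral excellent threefold $Z$ can be resolved by blowing up a subscheme supported in its singular locus. Indeed, by \cite{CP2} there is a proper resolution $Z'\to Z$ which is an isomorphism over the regular locus. By flattening, $Z'$ is dominated by the blow-up $Z_1$ of an ideal cosupported in $\mathrm{Sing}\,Z$. Principalize this ideal on $Z'$ by blowing up regular centres in its zero set \cite[Prop.~4.4]{CP1}. The result is regular and dominates $Z_1$. It is thus a blow-up of $Z_1$, hence of $Z$, with centre above $\mathrm{Sing}\,Z$.

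We globalize as in \cite{Tm2}. Cover a proper flat model by finitely many affines; their rings are excellent. Resolve over these affines one after the other. Each centre lies in the special fibre and extends by taking its closure. The closure stays in the singular locus, so the part already resolved is not changed. Finally apply the canonical embedded resolution of excellent surfaces \cite{CJS} to the reduced special fibre. Its centres depend only on this surface and on the traces of the earlier exceptional divisors, so they glue.
\end{proof}

The $S_v$ are smooth proper surfaces over $k$, hence projective. Let $\Sigma$ be the dual complex. Its vertices $v$, edges $e=vw$ and faces $f$ correspond to the components, the double curves $C_e=C_{vw}$ and the triple points. After blowing up strata and points, $\Sigma$ is simplicial and is the union of its faces. Let $\rho:X\to\Sigma$ be the retraction onto the skeleton. A covering of $\Sigma$ induces coverings of $\Xg$ and $X$, to which the following notation also applies.

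For a function $u$ which is affine on simplices put $D_u=\sum m_vu(v)S_v$, and
$$\delta_vu=D_u|_{S_v}=\sum_w m_w\big(u(w)-u(v)\big)\,S_w|_{S_v}\ \in N^1(S_v)_\R .$$
We say that $u$ is {\it psh} if all the classes $\delta_vu$ are pseudoeffective. We write $u^\pm=\max(\pm u,0)$ and $\deg_eu=D_u\cdot C_e$.

A simplicial subdivision of $\Sigma$ with rational vertices defines a normal toroidal model whose components are $\Q$-Cartier \cite{KK}. The map $\rho$ is unchanged, and $D_u$ is compatible with pull-back. Every such subdivision has a {\it regular} refinement, that is, one whose model is regular. Let $x$ be a new vertex and let $u$ be affine on the simplices of $\Sigma$.
\begin{itemize}
\item If $x$ is inside a face, then $S_x$ is toric and $\delta_xu=0$.
\item If $x$ is inside an edge $e$, then $S_x$ is fibred over $C_e$, and $\delta_xu$ is $\deg_eu$ times the class of a fibre.
\end{itemize}

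\begin{lm}\label{max}
\begin{enumerate}
\item If $\delta_vu$ is pseudoeffective and $u(w)\le u(v)$ for all neighbours $w$ of $v$, then equality holds for all of them.
\item On the covering of $X$ induced by a connected covering of $\Sigma$, bounded holomorphic functions are constant.
\item $b_1(\Sigma)\le q$.
\end{enumerate}
\end{lm}
\begin{proof}
For 1, intersect with an ample class. For 2, let $s\neq0$ be bounded and put $u(v)=-\mathrm{ord}_{S_v}(s)/m_v$. Then $\delta_vu$ is the trace of the horizontal part of $\mathrm{div}(s)$, so $u$ is psh. Its values at the vertices are discrete and bounded above, so $u$ is constant by 1. The horizontal part is then empty, and $s$ has no zero. Applied to $s-s(x)$, with $x$ a $K$-point, this shows that $s$ is constant.

If $a\in H^1(\Sigma,K)$ vanishes in $H^1(X,\O)$, there is a holomorphic $s$ on the covering induced by the universal cover of $\Sigma$ such that $s\circ g=s+a(g)$ for $g\in\pi_1(\Sigma)$. A finitely generated subgroup of $K$ is bounded. So $s$ is bounded, and $a=0$.
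\end{proof}

\subsection{An index theorem}
Let $\nu$ be the number of vertices of $\Sigma$. By the Hodge index theorem, the form $\langle\xi,\xi\rangle=\sum m_v\xi_v^2$ on $\bigoplus_vN^1(S_v)_\R$ is non-degenerate of positive index $\nu$. Call $\xi$ {\it matched} if $\xi_v\cdot C_{vw}=\xi_w\cdot C_{vw}$ for every edge. For a real 1-cochain $a$ put $\delta_va=\sum_wm_wa(v,w)C_{vw}$, and let $I$ be the image of the cocycles under $\delta=(\delta_v)_v$.

\begin{pr}\label{index}
Suppose that $X$ is not projective, $p_g=0$ and $q\le1$. Then
\begin{enumerate}
\item $b_1(\Sigma)=q=1$.
\item $I^\perp$ contains the matched classes and is negative semidefinite. Its isotropic vectors are the elements of $I$.
\item Let $\tilde\Sigma$ be the infinite cyclic cover of $\Sigma$, with deck group generated by $\gamma$. There is a psh function $u$ on $\tilde\Sigma$ with $u\circ\gamma=u\pm1$.
\end{enumerate}
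\end{pr}
\begin{proof}
One has
$$\langle\delta a,\xi\rangle=\sum_{\text{edges }vw}m_vm_w\,a(v,w)\,(\xi_v-\xi_w)\cdot C_{vw} ,$$
so the matched classes form the orthogonal of $I'=\mathrm{im}\,\delta$. The special fibre has degree 0 on $C_{vw}$. This gives $(\delta_va-\delta_wa)\cdot C_{vw}=-\sum_xm_x\,da(v,w,x)$, the sum being over the faces $vwx$. Therefore
$$\langle\delta a,\delta a\rangle=-\sum_{\text{faces }vwx}m_vm_wm_x\,da(v,w,x)^2 .$$
Thus $I'$ is negative semidefinite with null space $I$, and the matched classes have positive index $\nu-\dim I$.

We claim that a multiple of any rational matched class $\xi$ comes from a line bundle on $\Xg$. Represent a multiple of $\xi$ by line bundles on the $S_v$. Over $\bar\F_p$, numerically trivial line bundles and non-zero constants are torsion. So, after taking powers, our bundles are isomorphic along the double curves, and the isomorphisms are compatible at the triple points. We get a line bundle on the reduced special fibre. A power of it lifts to $\Xg\otimes R/p^2$. The logarithm identifies $1+p^2\O_\Xg$ with $\O_\Xg$, so the obstruction to lifting further lies in $H^2(\Xg,\O)$. This group is torsion because $p_g=0$, and the claim follows.

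The square of the resulting bundle on $X$ is a positive multiple of $\langle\xi,\xi\rangle$. By (R2) it is $\le0$, so $\dim I=\nu$. The cocycles form a space of dimension $\nu-1+b_1(\Sigma)$, so $b_1(\Sigma)\ge1$. Lemma \ref{max} now gives 1. Since $I$ is isotropic of dimension $\nu$, the quotient $I^\perp/I$ is negative definite, which gives 2.

By 1, the elements of $I$ are the $\delta u$ with $u\circ\gamma-u$ constant. Suppose that $I$ met the product of the pseudoeffective cones only in 0. By separation and Kleiman's criterion, $I^\perp$ would contain a collection of ample classes, contradicting 2. So there is a non-constant psh function $u$ with $u\circ\gamma-u$ constant. The constant is non-zero by Lemma \ref{max}.
\end{proof}

We can now see that {\it Theorem \ref{num} implies Theorem \ref{main}}. A class VII surface has $p_g=0$ and $q\le b_1=1$, and it is not projective. So $q=1$ and $\chi(\O_X)=0$. Noether's formula, a case of the Riemann--Roch theorem for smooth proper rigid spaces \cite[Satz 6.1]{An}, gives $\K^2=-b_2$.

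{\it From now until the end of section \ref{end} we assume {\rm(H)}.} By Lemma \ref{basic}, Proposition \ref{index} applies to $\Sigma$ and to its regular subdivisions.

\subsection{Flat line bundles}
Let $\tilde\Xg$, $\tilde X$ be the coverings induced by $\tilde\Sigma$. Let $\L_\lambda$ be the line bundle on $X$ whose sections are the functions $s$ on $\tilde X$ with $s\circ\gamma=\lambda s$. These bundles form a family $\L$ on $X\times\G_m$.

\begin{lm}\label{torsion}
\begin{enumerate}
\item $H^0(\K\otimes\L_\lambda)=H^2(\L_\lambda)=0$ for every $\lambda\in\C_p^\times$.
\item The direct images of $\L$ on $\G_m$, in all degrees, are torsion sheaves.
\item For $\mu\in K^\times$, the operator $\gamma^*-\mu$ is injective on $H^1(\tilde X,\O)$.
\end{enumerate}
\end{lm}
\begin{proof}
Euler characteristics are constant in the family, so $\K\cdot\L_\lambda=0$ and $\chi(\L_\lambda)=0$. Lemma \ref{basic} and Serre duality give 1. By Lemma \ref{max}, $H^0(\L_{-1})=0$, so $\L_{-1}$ is acyclic. The direct images are coherent and vanish near $-1$, which gives 2.

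On the direct image of $\O_{\tilde X}$ to $X$, the operator $\gamma^*-\mu$ is surjective. Let $\mathcal P_n$ be the kernel of its $n$-th power. A class in $H^1(\tilde X,\O)$ killed by $\gamma^*-\mu$ comes from $H^1(\mathcal P_1)$, where $\mathcal P_1=\L_\mu$. By 1 we have exact sequences
$$H^1(\mathcal P_1)\to H^1(\mathcal P_{n+1})\to H^1(\mathcal P_n)\to0 .$$
The bundle $\mathcal P_n$ is the restriction of $\L$ to the subscheme of length $n$ at $\mu$. So $h^1(\mathcal P_n)$ is bounded, by 2. For large $n$ the first arrow is therefore zero, and our class vanishes.
\end{proof}

\section{Convex cuts}\label{cuts}

\subsection{A convex automorphic function}
Let $e$ be an edge of $\tilde\Sigma$. For a face $f\supset e$, let $\tau_f$ be the barycentric coordinate of the vertex opposite to $e$, and $m_f$ the multiplicity of this vertex. Thus $\deg_e\tau_f=m_f$. On the union of these faces choose a facewise affine function $t$, with rational values at the vertices, which is non-constant on $e$ and has $\deg_et=0$. Then $(t,\tau_f)$ are coordinates on $f$. For $x$ inside $e$ and small $\epsilon>0$, let $x_f(\epsilon)\in f$ be the point $(t(x),\epsilon)$.

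\begin{pr}\label{limit}
After possibly inverting $\gamma$, there is a continuous function $u$ on $\tilde\Sigma$ which is convex on each face and satisfies $u\circ\gamma=u-1$ and
\begin{equation}\label{star}
\sum_{f\supset e}m_f\big(u(x_f(\epsilon))-u(x)\big)\ge0
\end{equation}
whenever the points $x_f(\epsilon)$ are defined.
\end{pr}
\begin{proof}
Choose successively finer regular subdivisions $\Sigma_n$ such that every rational segment in a face is eventually a union of edges. Proposition \ref{index} gives psh functions $u_n$ on $\tilde\Sigma_n$. Passing to a subsequence, we may assume that $u_n\circ\gamma=u_n-1$. We intersect $\delta_xu_n$ with three kinds of nef classes.

(a) Let $x$ be an interior vertex of a segment made of edges of $\tilde\Sigma_n$. If $x$ is inside a face of $\tilde\Sigma$, the segment defines a ruling of the toric surface $S_x$. If the segment lies in an edge $e$, we use $S_x\to C_e$. In both cases the general fibre meets exactly the two double curves given by the segment. It is orthogonal to $\delta_xg$ when $g$ is affine on the simplices of $\tilde\Sigma$. Hence $u_n$ is convex on the segment.

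(b) Let $x$ be a rational point inside $e$, and let $n$ be so large that the segments $\{t=t(x)\}$ are made of edges. The effective divisors $\delta_x(t-t(x))^\pm$ are disjoint and numerically equivalent. Their class is therefore nef, and has degree 0 on all double curves except those given by these segments. Its product with $\delta_xu_n$ is a linear combination of the slopes of $u_n$ along the segments. Replacing $u_n$ by $\tau_f$ shows that the coefficients are a common positive multiple of the $m_f$. With (a), this proves (\ref{star}) for $u_n$ at $x$.

(c) Let $v$ be a vertex of $\tilde\Sigma$. Use the pull-back of a fixed ample class $\omega_v$ of the original component $S_v$. Only the directions of the edges $vw$ of $\tilde\Sigma$ contribute, and we obtain
$$\sum_wm_w(\omega_v\cdot C_{vw})\,\partial_{vw}u_n\ge0 .$$
Here $\partial_{vw}$ is the slope at $v$ along $vw\simeq[0,1]$. The coefficients are found by testing on functions affine on $\tilde\Sigma$.

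Normalize $u_n$ to have maximum 0 on a fixed set of representatives of the vertices of $\Sigma$. By automorphy, $u_n$ is bounded above at each vertex of $\tilde\Sigma$. By (a), $\partial_{vw}u_n\le u_n(w)-u_n(v)$, so (c) propagates lower bounds from a vertex to its neighbours. Hence $u_n$ is bounded at each vertex. The slopes $\partial_{vw}u_n$ are then bounded above by (a) and below by (c). So the $u_n$ are uniformly Lipschitz on each edge.

Let $x$ be a rational point inside $e$. For large $n$, (a) gives $u_n(x_f(\epsilon))-u_n(x)\le c_x\epsilon$, with $c_x$ independent of $n$. Then (b) gives
\begin{equation}\label{lip}
|u_n(x_f(\epsilon))-u_n(x)|\le c'_x\epsilon .
\end{equation}
In particular $u_n$ is bounded below at an interior rational point of each face. By convexity it is bounded at every rational point. A subsequence converges at all rational points, and the limit is bounded and convex on each face. A bounded convex function on the interior rational points of a triangle extends continuously to the closed triangle. By (\ref{lip}) the extension agrees with the limit on the edges. Finally (\ref{star}) follows by continuity.
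\end{proof}

\subsection{The dichotomy}
A {\it cut} is a finite connected graph $\Gamma\subset\tilde\Sigma$ which avoids the vertices, has a product neighbourhood $\Gamma\times(-1,1)$, and projects injectively onto a subset of $\Sigma$ with connected complement. As $b_1(\Sigma)=1$, the space $\tilde\Sigma$ is obtained by stacking copies of this complement. So $\Gamma$ bounds a closed connected set $\Omega$ with $\gamma\Omega\subset\Omega\setminus\Gamma$.

Suppose that $\Gamma$ consists of segments not lying in edges. Its {\it nodes} are its corners inside faces and its crossing points with edges. It is {\it rational} if the nodes are rational. Near a crossing point $x\in e$ we have $\Omega=\{\ell_x\le0\}$, where $\ell_x$ is facewise affine and non-constant on $e$. This function is unique up to a positive factor. A crossing point is {\it strict} if $\deg_e\ell_x>0$, and a corner is {\it strict} if the angle of $\Omega$ there is $<\pi$.

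The cut is {\it strictly convex} if all its nodes are strict. It is {\it flat} if it has no corner, all the $\deg_e\ell_x$ vanish, and the $\ell_x$ can be scaled so that they glue to a function $g$ near $\Gamma$.

\begin{pr}\label{dich}
There is a rational cut which is strictly convex or flat.
\end{pr}
\begin{proof}
Let $u$ be as in Proposition \ref{limit}. Choose $c$ different from the values of $u$ at the vertices, from its minima on edges and faces, and from its values where the restriction to an edge is not differentiable. This excludes a countable set. The set $\{u=c\}$ is a finite two-sided graph made of convex arcs, and it projects injectively to $\Sigma$. The classes dual to its components add up to a generator of $H^1(\Sigma,\Z)$. Each of them is zero or primitive, according as the component separates $\Sigma$ or not. So one component $\Gamma$ is dual to this generator. It is a cut, and near $\Gamma$ one has $\Omega=\{u\le c\}$.

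Let $x\in\Gamma\cap e$. The derivatives $\partial u/\partial\tau_f$ at $x$ are $<+\infty$ by convexity, so they are finite by (\ref{star}). On each face the directional derivative of $u$ at $x$ is sublinear, and it is linear along $e$. It is therefore linear. We obtain a facewise affine function $g_x$ with
$$g_x(x)=0,\qquad g_x\le u-c\ \text{ on each } f\supset e,\qquad \deg_eg_x\ge0 .$$
The last inequality is (\ref{star}).

Replace each arc of $\Gamma$ which is not straight by a close inscribed polygon having at least one corner. All the corners are strict. Scale $\ell_x$ so that $\ell_x=g_x$ on $e$. A segment issuing from $x$ ends at a point where $u=c$, hence where $g_x\le0=\ell_x$. So $\ell_x=g_x+\sum\kappa_f\tau_f$ with $\kappa_f\ge0$, and
\begin{equation}\label{weak}
\deg_e\ell_x=\deg_eg_x+\sum m_f\kappa_f\ge0 .
\end{equation}

{\it Case 1: some node is strict.} Move it slightly into the interior of $\Omega$, along its edge if it is a crossing point. Strict nodes remain strict. At each adjacent crossing point the coefficient of some $\tau_f$ increases, so this point becomes strict. The other nodes are not affected. As $\Gamma$ is connected, finitely many such moves make all nodes strict. Strictness is open, so we can take the nodes rational.

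{\it Case 2: no node is strict.} Then all arcs are straight, and (\ref{weak}) gives $\ell_x=g_x$ and $\deg_eg_x=0$. Let $[x,y]\subset f$ be an arc, with $y$ on the edge $e'$. On $e'$ we have $g_x\le u-c$, with equality at the point of differentiability $y$. So $g_x=g_y$ on $e'$. Both vanish at $x$, so they agree on $f$. Thus $\Gamma$ is flat. The conditions $\deg_eg_x=0$ and $g_x|_f=g_y|_f$ are linear equations with rational coefficients. A nearby rational solution defines a flat rational cut.
\end{proof}

\section{Flat cuts}\label{flat}

\begin{lm}\label{harm}
Let $\Gamma$ be a flat rational cut. There are a regular subdivision of $\Sigma$, a number $\mu\in\Q_{>0}$ and a function $h$ on $\tilde\Sigma$, affine on the new simplices and rational at the vertices, such that
$$\delta_vh=0\ \text{ for all } v,\qquad h\circ\gamma=\mu h+\mathrm{const},\qquad \{h=0\}=\Gamma .$$
\end{lm}
\begin{proof}
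Scale $g$ to be rational. Choose a regular subdivision containing $\Gamma$, so fine that the star of $\Gamma$ lies in the domain of $g$ and embeds in $\Sigma$. For $v\in\Gamma$ put $\theta_v=\delta_vg^+=\delta_vg^-$, and put $\theta_v=0$ at the other vertices of the subdivided $\Sigma$. For $v\in\Gamma$ the class $\theta_v$ has two disjoint effective representatives. So it is nef and non-zero, $\theta_v^2=0$, and $\theta_v\cdot C_{vw}=0$ for $w\notin\Gamma$. For an edge $vw$ of $\Gamma$,
$$\theta_v\cdot C_{vw}=\theta_w\cdot C_{vw}=D_{g^+}\cdot C_{vw}>0 .$$
Thus $\theta$ is matched and isotropic. By Proposition \ref{index}, $\theta=\delta\psi$ for a function $\psi$ with rational values at the vertices and $\psi\circ\gamma=\psi+d$. As $\psi$ is psh and non-constant, $d\ne0$.

The equations $\delta_v\psi\cdot\theta_v=0$ say that $\psi|_\Gamma$ is harmonic for positive weights. So it is constant, and we may assume that it is 0. Between $\gamma^j\Gamma$ and $\gamma^{j+1}\Gamma$ we have $\delta\psi=0$. Lemma \ref{max}, applied to $\pm\psi$, shows that there $\psi$ lies strictly between $jd$ and $(j+1)d$. In particular $\psi$ vanishes exactly on $\Gamma$ and changes sign across it.

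For $v\in\Gamma$, the divisors $\delta_v\psi^\pm$ are effective, non-zero, disjoint and orthogonal to $\theta_v$. Their difference is $\theta_v$, so their squares add up to 0. By the Hodge index theorem, $\delta_v\psi^\pm=a^\pm\theta_v$ with $a^\pm\in\Q_{>0}$. Intersecting with $C_{vw}$ for the edges of $\Gamma$ shows that $a^\pm$ do not depend on $v$. Let $G$ be an increasing piecewise linear function with $G(0)=0$ and rational slopes, whose slope is multiplied by $a^-/a^+$ at each point of $d\Z$. Then $h=G\circ\psi$ has the required properties.
\end{proof}

\begin{pr}\label{noflat}
There is no flat rational cut.
\end{pr}
\begin{proof}
Take $h$ as in Lemma \ref{harm}, and let $\Delta$ be the reduced special fibre of the corresponding model $\tilde\Xg$. A unit which is 1 on $\Delta$ has locally a power in $1+p^2\O$. So the logarithm gives an exact sequence of sheaves
$$0\to\O_{\tilde\Xg}\otimes\Q\to\O_{\tilde\Xg}^\times\otimes\Q\to\O_\Delta^\times\otimes\Q\to0 .$$
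Since $k^\times\otimes\Q=0$, the last sheaf has no non-trivial global section. So $H^1(\tilde X,\O)$ embeds in $H^1(\O_{\tilde\Xg}^\times\otimes\Q)$.

The $\Q$-divisor $D_h$ defines a torsor under $\O_{\tilde\Xg}^\times\otimes\Q$, whose class $\eta$ satisfies $\gamma^*\eta=\mu\eta$. On each $S_v$ this torsor is trivial, because numerically trivial line bundles are torsion. Trivializations on a component or on a double curve are unique, so they glue to a trivialization on $\Delta$. Therefore $\eta\in H^1(\tilde X,\O)$, and Lemma \ref{torsion} gives $\eta=0$.

A multiple of $D_h$ is thus principal on any quasi-compact open subset of $\tilde\Xg$. So there is a holomorphic function $s$ near $\rho^{-1}(\Gamma)$ such that $\log|s|$ is a non-zero multiple of $h\circ\rho$. Let $a\in\C_p$ be a value of $s$ on $\rho^{-1}(\Gamma)$. The set $\{s=a\}$ lies in the compact set $\rho^{-1}(\Gamma)$, a neighbourhood of which embeds in $X$. So it defines a non-zero effective divisor $C$ on $X_{\C_p}$. The principal parts $(s-a)^{-1}$ and $(s-a)^{-2}$ are independent sections of $\O(2C)/\O$. As $q=1$, we get $h^0(\O(2C))\ge2$, which contradicts Lemma \ref{basic}.
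\end{proof}

\section{Filling in the end}\label{fill}

By Propositions \ref{dich} and \ref{noflat} there is a strictly convex rational cut $\Gamma$. Triangulate $\Sigma$ so that $\Gamma$ becomes a subcomplex whose only vertices are its nodes. From now on $\Xg$ denotes the corresponding toroidal model. The strata indexed by the simplices of $\Omega$ form an open formal subscheme $\Ug\subset\tilde\Xg$, with generic fibre $U=\rho^{-1}(\Omega)$. The space $U$ is connected and has a $K$-point, so it is geometrically connected. Moreover $\gamma U\subset\mathrm{Int}\,U$ and $\bigcap_j\gamma^jU=\emptyset$. We write $\tilde X_N$, $U_N$ for the reductions of $\tilde\Xg$, $\Ug$ modulo $\varpi^N$.

\subsection{Lifting functions}
The irreducible components of $U_1$ are the proper surfaces $S_v$ with $v\in\Omega\setminus\Gamma$, and open subsets $S_x^\circ\subset S_x$ for the nodes $x$.

\begin{lm}\label{semi}
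Each $S_x^\circ$ is proper and birational over an affine surface. Every coherent sheaf on $U_N$ with quasi-compact support has $H^1$ of finite length.
\end{lm}
\begin{proof}
At a corner, $S_x^\circ$ is toric and the support of its fan is a strictly convex two-dimensional cone. At a crossing point, $S_x^\circ$ is the complement of the effective divisor $H=\delta_x\ell_x^+$. We have $H\equiv\delta_x\ell_x+\delta_x\ell_x^-$. The first term is a positive multiple of the fibre of $S_x\to C_e$, and the second is disjoint from $H$. Since $H$ has a component dominating $C_e$, it is nef with $H^2>0$. Such a divisor on a surface over $\bar\F_p$ is semiample \cite{Ke}. This proves the first statement.

It follows that coherent sheaves on each component have finite-dimensional $H^1$. The second statement is obtained by d\'evissage.
\end{proof}

For coherent sheaves on $\tilde X_N$ or $U_N$, let $H^i_c$ be the cohomology of the finitely supported \v Cech cochains of a locally finite affine covering. It is the direct limit of the $H^i$ of the coherent subsheaves with quasi-compact support, so it does not depend on the covering. Let $\hat C(\tilde\Xg)$ and $\hat C(\Ug)$ be the $\varpi$-adic completions of the complexes of finitely supported cochains of $\O$. They are torsion free. The elements of $H^0(\hat C(\Ug))$ are the functions $s$ on $\Ug$ with $\sup_{\gamma^jU}|s|\to0$.

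\begin{pr}\label{lift}
There is an $N$ such that every element of $H^0_c(U_N,\O)$ is congruent modulo $\varpi$ to an element of $H^0(\hat C(\Ug))$.
\end{pr}
\begin{proof}
{\it Step 1.} For a $\gamma$-invariant covering, $\hat C(\tilde\Xg)$ is a complex of modules over $\Lambda=R\langle T,T^{-1}\rangle$. It computes the cohomology of $\L$ on $\Xg\hat\otimes\Lambda$. This cohomology is finitely generated by properness, and torsion by Lemma \ref{torsion}. Choose a non-zero element of $\Lambda$ which kills it, and write its square as $\varpi^a\Theta$ with $\Theta\notin\varpi\Lambda$. Then $\varpi^a\Theta$ kills $H^1_c(\tilde X_N,\O)$ for every $N$. As $\Lambda/(\varpi^N,\Theta)$ has finite length, so has $\varpi^aH^1_c(\tilde X_N,\O)$.

{\it Step 2.} Fix $j$ so large that no vertex of $\gamma^j\Omega$ is adjacent to $\Gamma$. Let $\J_-\subset\O_{\tilde X_N}$ be the ideal of sections supported on the components indexed by $\gamma^j\Omega$. Let $\J_+$ be the ideal of sections supported on the other components. The map $\J_-\oplus\J_+\to\O$ is an isomorphism outside a proper curve contained in $U_N$. So, modulo modules of finite length,
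$$H^1_c(\tilde X_N,\O)\simeq H^1_c(\J_-)\oplus H^1_c(\tilde X_N,\J_+),\qquad H^1_c(U_N,\O)\simeq H^1_c(\J_-)\oplus H^1(U_N,\J_+).$$
The last term has finite length by Lemma \ref{semi}. Hence $\varpi^aH^1_c(U_N,\O)$ has finite length for every $N$.

{\it Step 3.} Put $M=H^1(\hat C(\Ug))$. Since $M/\varpi^{a+1}M$ embeds in $H^1_c(U_{a+1},\O)$, the space $\varpi^aM/\varpi^{a+1}M$ is spanned by finitely many classes $\varpi^a[\zeta_i]$. For every 1-cocycle $\xi$ we can write
$$\varpi^a\xi=\sum c_i\varpi^a\zeta_i+d\eta+\varpi^{a+1}\xi' ,$$
with $c_i\in R$ and $\xi'$ a cocycle. Iterating and using the completeness of $\hat C(\Ug)$, we see that $\varpi^aM$ is finitely generated. So the torsion of $M$ is killed by some $\varpi^r$.

Take $N=r+1$, and lift an element of $H^0_c(U_N,\O)$ to a cochain $s$. Then $ds=\varpi^{r+1}\xi$, where $\xi$ is a cocycle with torsion class. So $\varpi^r\xi=d\eta$, and $s-\varpi\eta$ is the required function.
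\end{proof}

\begin{lm}\label{coord}
There are $z_1,\dots,z_n\in H^0(\hat C(\Ug))$ such that the reduction of $z=(z_1,\dots,z_n)$ is proper on each component of $U_1$, and is a closed immersion with non-empty source over $\{z_1\ne0\}$.
\end{lm}
\begin{proof}
Both properties depend only on $z$ modulo $\varpi$. By Proposition \ref{lift} it suffices to find the $z_i$ in $H^0(U_N,\J_+)$.

The map $\J_+\to\O_{S_x^\circ}$ is surjective. By Lemma \ref{semi}, the image of $H^0(U_N,\J_+)$ has finite codimension in the finitely generated algebra $\O(S_x^\circ)$. This algebra is therefore finite over a subalgebra generated by finitely many elements of the image. These elements define a proper map on $S_x^\circ$.

Next choose an affine open set $W\subset U_N$ meeting some $S_x^\circ$. Let $\J$ be the product of $\J_+$ and the ideal of $U_N\setminus W$. Its image in $\O_{S_x^\circ}$ is a non-zero ideal, so it has infinite-dimensional $H^0$. By Lemma \ref{semi}, some $z_1\in H^0(\J)$ is non-zero on $S_x^\circ$. The set $\{z_1\neq0\}\subset W$ is affine and non-empty. Generators of its ring, multiplied by a large power of $z_1$, extend to sections of $\J_+$. We take all the functions so obtained.
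\end{proof}

\subsection{The normal surface}
We now extend scalars to $\C_p$.

\begin{pr}\label{Y}
There are a normal affinoid surface $Y$, a rigid point $o$ in its interior and a morphism without boundary $\Phi:U\to Y$ such that
\begin{enumerate}
\item the sets $\Phi(\gamma^jU)$ converge to $o$;
\item over $Y\setminus\{o\}$, the morphism $\Phi$ is the minimal resolution.
\end{enumerate}
\end{pr}
\begin{proof}
Consider $z:U\to\mathbb B^n$, where $\mathbb B^n$ is the closed unit polydisc. Its reduction is proper on each component, so $z$ has no boundary \cite[\S4]{Tm1}. Since $z(\gamma^jU)\to0$, it is proper over $\mathbb B^n\setminus\{0\}$. Its image there is an irreducible analytic surface, by Kiehl's proper mapping theorem and Lemma \ref{coord}. By the Remmert--Stein theorem \cite{Lu}, the closure of this surface in $\mathbb B^n$ is analytic. Let $Y$ be its normalization and $\Phi$ the lift of $z$.

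The sets $\Phi(\gamma^jU)$ are connected and nested, and they approach the finite fibre of $Y$ over 0. So they converge to one point $o$, and $\Phi$ is proper over $Y\setminus\{o\}$. It is an isomorphism over $\{|z_1|=1\}$, so it is bimeromorphic. By Lemma \ref{basic}, $\K$ has non-negative degree on every compact curve of $\tilde X$. Thus $U$ has no $(-1)$-curve, and (R3) gives 2.
\end{proof}

\section{End of the proof}\label{end}

Let $V\to Y$ be the minimal resolution and $E$ the fibre over $o$. It is a connected curve or a point. Put $Z=\Phi^{-1}(o)$, so that $U\setminus Z\simeq V\setminus E$. Holomorphic functions on $Y\setminus\{o\}$ extend to $Y$, by normality \cite{Lu}. Hence $\O(U)=\O(Y)$, and $\gamma$ induces $\bar F:Y\to Y$ with $\bar F\Phi=\Phi\gamma$. By Proposition \ref{Y}, $\bar F(o)=o$ and $\bar F^j(Y)\to o$. In particular $\gamma Z\subset Z$.

Glue a copy of $V$ to $U\setminus\gamma Z$ along $V\setminus E\simeq\gamma(U\setminus Z)$. Since $\gamma Z$ lies in the interior of $\gamma U$, we obtain a smooth separated compact surface $V_1$. Let $\sigma:V\to\mathrm{Int}\,V_1$ be the inclusion of this copy. The maps $\Phi$ and $\bar F$ glue to a morphism $V_1\to Y$. It has no boundary, so it is proper, and it is the minimal resolution outside $o$. By (R3) it factors through a composition of blow-ups $\pi:V_1\to V$ with centres above $E$, and
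\begin{equation}\label{fibre}
\pi^{-1}(E)=\sigma(E)\sqcup(Z\setminus\gamma Z).
\end{equation}
The map $F=\pi\sigma:V\to V$ lifts $\bar F$.

\begin{lm}\label{notiso}
$\pi$ is not an isomorphism.
\end{lm}
\begin{proof}
Suppose that it is. Then $F$ embeds $E$ in itself, so $F(E)=E$, and $F$ is an automorphism of the germ $(V,E)$. By (\ref{fibre}), $Z=\gamma Z$. Hence $Z=\emptyset$ and $U=V\setminus E$.

The space $M=H^0(V,\K_V)$ is a finite $\O(Y)$-module of rank one. The operator $F^*$ on $M$ is completely continuous, because $F(V)\subset\mathrm{Int}\,V$. It is invertible on the non-zero finite-dimensional quotient $M/\mathfrak m_oM$. So $F^*-\lambda$ fails to be surjective for some $\lambda\neq0$. By the Fredholm alternative \cite{Se} it is not injective. An eigenvector is a 2-form $\eta$ on $U$ with $\gamma^*\eta=\lambda\eta$. It extends to $\tilde X$ by this equation, contradicting Lemma \ref{torsion}.
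\end{proof}

\begin{lm}\label{point}
The sets $F^j(V)$ converge to a rigid point $y\in E$.
\end{lm}
\begin{proof}
The connected sets $F^j(E)$ decrease, so for large $j$ they equal a curve or a point $E'$, with $F(E')=E'$. Suppose that $E'$ is a curve. Then $F$ permutes its components $E_i$, and $\sigma(E_i)$ is the strict transform of $F(E_i)$. So $E_i^2\le F(E_i)^2$, and summing over $i$ gives equality. No centre of $\pi$ lies above $E'$, and $F$ is an automorphism of the germ $(V,E')$.

It follows that $F$ permutes the branches of $E$ which meet $E'$ without lying in it. Such a branch would lie in every $F^j(E)$, so there is none. As $E$ is connected, $E'=E$. Then $\pi$ is an isomorphism, contrary to Lemma \ref{notiso}.

Hence $E'=\{y\}$. The compact set $\bigcap F^j(V)$ lies in $E$ and is mapped onto itself by $F$, so it is $\{y\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{num}]
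{\it Kato's description.} The maps $F^j\pi\gamma^{-j}$ on $\gamma^j(U\setminus\gamma Z)$, $j\ge0$, all lift $\Phi$. They glue to a morphism $\Psi:U\to V$ with $\Psi\gamma=F\Psi$. By Lemma \ref{point}, $\Psi$ is proper over $V\setminus\{y\}$. It is bimeromorphic and $U$ has no $(-1)$-curve, so it is an isomorphism there. Define $\Psi_1:U\to V_1$ as the identity on $U\setminus\gamma Z$ and as $\sigma\Psi\gamma^{-1}$ on $\gamma U$. Then $\Psi_1$ is an isomorphism over $V_1\setminus\{\sigma(y)\}$, and $\Psi=\pi\Psi_1$. So $\pi$ consists of $b\ge1$ blow-ups above $y$.

By Lemma \ref{point} and the Cauchy estimates, the powers of $d_yF$ tend to 0. After a linear change of coordinates and a rescaling, we find a closed unit bidisc $B\subset V$, centred at $y$, on which $\|F(z)\|\le r\|z\|$ for some $r<1$. Put $\hat B=\pi^{-1}(B)$, $W=\Psi^{-1}(B)$ and $W^\circ=\Psi^{-1}(B^\circ)$. Then $\gamma W\subset W^\circ$, and $\gamma^jU\subset W\subset U$ for large $j$. So $X$ is obtained from $W\setminus\gamma W^\circ$ by identifying $W\setminus W^\circ$ with its image under $\gamma$. The map $\Psi_1$ identifies $W\setminus\gamma W^\circ$ with $\hat B\setminus\sigma(B^\circ)$, and $\gamma$ with $\sigma\pi$. Thus $X$ is a Kato surface.

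{\it The number of blow-ups.} The square of a line bundle is the total mass of a measure which is determined locally by any model metric \cite{Gu}. Choose model metrics on $\K_X$ and $\K_{\P^2}$ which agree near a sphere inside the shell. Cut both surfaces along this sphere, and cap the two ends of $X$ with the two pieces of $\P^2$. The result is $\P^2$ blown up $b$ times, and the metrics glue. Hence $\K_X^2+9=9-b$.

{\it The curves.} Put $Z'=\Psi^{-1}(y)$. Iterating the construction of $\hat B$, we identify $W\setminus\gamma^jZ'$ with the complement of a point $y_j$ in a $jb$-fold blow-up of $B$. So $Z'$ is a normal crossing curve with rational components. A component is non-compact only if its closure contains $y_j$ for all large $j$, so at most two components are non-compact. The forward translates of a component are distinct, because $\bigcap\gamma^jW=\emptyset$. So all components are compact.

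These components are the forward translates of the $b$ components which come from $\pi$ and do not lie in $\gamma Z'$. They project to $b$ distinct rational curves of $X$. Finally, the exceptional divisor of each blow-up of $B$ is connected, so $Z'$ contains connected subcurves with arbitrarily many components. The dual graph of its image in $X$ is therefore not a forest, and $X$ has a cycle.
\end{proof}

\section{Class VII surfaces without curves}\label{ex}

We prove Theorem \ref{inoue}. Lift $A_0$ to an elliptic curve $A$ over $\Z_p$, and let $G$ be its universal vector extension \cite{MM}. It classifies line bundles of degree 0 with connection on $A$, it is an extension of $A$ by $\G_a$, and $\mathrm{Lie}\,G=H^1_{dR}(A/\Z_p)$. Let $\Gg$ be its $p$-adic completion and $G_0$ its special fibre.

The pull-backs of a connection by local lifts of Frobenius glue by Taylor's formula, which converges because $p$ is odd. This defines an endomorphism $\varphi$ of $\Gg$. Its differential is the crystalline Frobenius, with eigenvalues $\alpha,\beta$ and determinant $p$. Modulo $p$, it is the projection $G_0\to A_0$ followed by $L\mapsto(\mathrm{Fr}^*L,\nabla^{\rm can})$. By Cartier descent the second map is a closed immersion. Its image $J\subset G_0$ has degree $p$ over $A_0$.

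Blow up $J$ in $\Gg$, and let $\Gg'$ be the complement of the strict transform of $G_0$. This is the dilatation of $\Gg$ along $J$. It is a smooth formal group scheme whose special fibre is an extension of $J$ by $\G_a$, and $\varphi$ factors through a homomorphism $\varphi':\Gg\to\Gg'$.

\begin{lm}
$\varphi'$ is an isomorphism.
\end{lm}
\begin{proof}
Both $\varphi$ and $\Gg'\to\Gg$ have Jacobian $p$ up to a unit, so $\varphi'$ is \'etale. On the special fibres it covers the isomorphism $A_0\to J$. Let $\eta$ be an invariant form generating $\Omega^1_A$. Taylor's formula gives $\varphi(\O,d+s\eta)=\exp(s\,d\varphi(\eta))$, with $d\varphi(\eta)\in p\,\mathrm{Lie}\,G$. This is linear in $s$ modulo $p^2$. So the map induced by $\varphi'$ between the subgroups $\G_a$ of the special fibres is linear and \'etale, hence an isomorphism.
\end{proof}

The exceptional divisor $P$ is thus the $\P^1$-bundle compactifying $G_0\to A_0$. Its section at infinity $J_\infty$ has square 0 and is disjoint from the copy of $J$ in $P$. Therefore
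\begin{equation}\label{pJ}
J\equiv pJ_\infty\quad\text{on }P .
\end{equation}
Blow up this copy of $J$, and continue indefinitely. We get a formal scheme whose special fibre is a chain $G_0\cup P_1\cup P_2\cup\cdots$, on which $\varphi$ acts as a shift. Its direct limit under $\varphi$ is a doubly infinite chain $\tilde\Xg$, on which $\varphi$ induces an automorphism $\gamma$. The quotient $\Xg$ is a proper semistable formal scheme. Its special fibre is $P$ with $J$ glued to $J_\infty$. Let $X$ be its generic fibre. Then $\chi(\O_X)=\chi(\O_P)-\chi(\O_J)=0$. The invariant vector fields of $G$ trivialize the tangent bundle of $\tilde X$, and $\alpha\ne\beta$. So $T_X=\L_\alpha\oplus\L_\beta$ over $\C_p$.

{\it $X$ has no curve.} Let $C$ be a curve on $X_{\C_p}$. A power of $\O(C)$ extends to $\Xg\hat\otimes\O_{\C_p}$. Indeed, over the generic fibre of a formal affine this bundle descends to a finite extension of $\Q_p$, over which the model is $\Q$-factorial. The local extensions agree after scaling, because the special fibre is reduced and irreducible.

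Scale the section defining this multiple of $C$ so that its reduction is non-zero, and let $C_0$ be the resulting divisor on $P$. The gluing gives $C_0\cdot J=C_0\cdot J_\infty$, so both vanish by (\ref{pJ}). Each component of $C_0$ is therefore $J$, $J_\infty$, or disjoint from both. So the preimage of $C_0$ in the chain has proper connected components, and $\tilde X$ contains a compact curve. A translate of this curve lies in $G^{\rm an}$, so by GAGA it is a complete curve in $G_{\C_p}$. Its fibrewise barycentre is a section of the $\G_a$-torsor $G_{\C_p}\to A_{\C_p}$. This is impossible, since the torsor is non-trivial.

{\it The invariants.} Let $s$ be a non-zero section of $\L_\lambda$, with $\lambda\in\bar\Q_p^\times$. It has no zero. Its orders along the components $P_i$ form an arithmetic progression, whose difference $d$ satisfies $d(J-J_\infty)\equiv0$. By (\ref{pJ}), $d=0$. So $s$ is bounded, and $\lambda=1$ by Lemma \ref{max}. Since $\K=\L_{1/p}$ and $\alpha,\beta\ne1$, we get $\kod(X)=-\infty$ and $h^{1,0}=0$. Hence $q=b_1=1$, and $b_2=h^{1,1}=-\chi(\Omega^1_X)=0$. \qed

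\begin{thebibliography}{DOT}
\bibitem[An]{An} G. Andreychev, {\it $K$-Theorie adischer R\"aume}, arXiv:2311.04394.
\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre, M. Jonsson, {\it Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. 25 (2016).
\bibitem[Br]{Br} M. Brunella, {\it A characterization of Inoue surfaces}, Comment. Math. Helv. 88 (2013).
\bibitem[Ca]{Ca} D. Cartwright, {\it Combinatorial tropical surfaces}, preprint, 2015.
\bibitem[CJS]{CJS} V. Cossart, U. Jannsen, S. Saito, {\it Desingularization: invariants and strategy}, Lecture Notes in Math. 2270 (2020).
\bibitem[CP1]{CP1} V. Cossart, O. Piltant, {\it Resolution of singularities of threefolds in positive characteristic I}, J. Algebra 320 (2008).
\bibitem[CP2]{CP2} V. Cossart, O. Piltant, {\it Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).
\bibitem[DOT]{DOT} G. Dloussky, K. Oeljeklaus, M. Toma, {\it Class VII$_0$ surfaces with $b_2$ curves}, Tohoku Math. J. 55 (2003).
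\bibitem[FFR]{FFR} L. Fantini, C. Favre, M. Ruggiero, {\it Links of sandwiched surface singularities and self-similarity}, Manuscripta Math. 162 (2020).
\bibitem[Gu]{Gu} W. Gubler, {\it Tropical varieties for non-archimedean analytic spaces}, Invent. Math. 169 (2007).
\bibitem[HL]{HL} R. Harvey, H. B. Lawson, {\it An intrinsic characterization of K\"ahler manifolds}, Invent. Math. 74 (1983).
\bibitem[KK]{KK} K. Kato, {\it Toric singularities}, Amer. J. Math. 116 (1994).
\bibitem[Ka1]{Ka1} Ma. Kato, {\it Compact complex manifolds containing ``global'' spherical shells I}, Proc. Int. Symp. Algebraic Geometry, Kyoto 1977.
\bibitem[Ka2]{Ka2} Ma. Kato, {\it Compact complex surfaces containing global strongly pseudoconvex hypersurfaces}, Tohoku Math. J. 31 (1979).
\bibitem[Ke]{Ke} S. Keel, {\it Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).
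\bibitem[La]{La} A. Lamari, {\it Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999).
\bibitem[Li]{Li} X. Li, {\it On classification of Class VII surfaces}, arXiv:2612.13323.
\bibitem[L\"u]{Lu} W. L\"utkebohmert, {\it Der Satz von Remmert--Stein in der nichtarchimedischen Funktionentheorie}, Math. Z. 139 (1974).
\bibitem[MM]{MM} B. Mazur, W. Messing, {\it Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370 (1974).
\bibitem[Mi]{Mi} K. Mitsui, {\it Minimal models of rigid analytic surfaces}; {\it Criterion for minimality of rigid analytic surfaces}; {\it Classification of rigid analytic surfaces}, Kyoto University preprints, 2009.
\bibitem[Na]{Na} I. Nakamura, {\it Towards classification of non-K\"ahlerian complex surfaces}, Sugaku Expositions 2 (1989).
\bibitem[OA]{OA} OpenAI, {\it Global spherical shells on minimal surfaces of class VII}, preprint, 2026, github.com/openai/math.
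\bibitem[Sc]{Sc} P. Scholze, {\it $p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[Se]{Se} J.-P. Serre, {\it Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES 12 (1962).
\bibitem[Ta]{Ta} C. H. Taubes, {\it Gauge theory on asymptotically periodic 4-manifolds}, J. Differential Geom. 25 (1987).
\bibitem[Te1]{Te1} A. Teleman, {\it Donaldson theory on non-K\"ahlerian surfaces and class VII surfaces with $b_2=1$}, Invent. Math. 162 (2005).
\bibitem[Te2]{Te2} A. Teleman, {\it Instantons and curves on class VII surfaces}, Ann. of Math. 172 (2010).
\bibitem[Tm1]{Tm1} M. Temkin, {\it On local properties of non-Archimedean analytic spaces}, Math. Ann. 318 (2000).
\bibitem[Tm2]{Tm2} M. Temkin, {\it Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. 219 (2008).
\bibitem[Ue]{Ue} K. Ueno, {\it Compact rigid analytic spaces, with special regard to surfaces}, Adv. Stud. Pure Math. 10 (1987).
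\bibitem[Vo]{Vo} H. Voskuil, {\it Non-archimedean Hopf surfaces}, S\'em. Th\'eor. Nombres Bordeaux 3 (1991).
\end{thebibliography}
\end{document}
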